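# Robustly transitive geodesic flows on manifolds without Anosov metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every finitely presented group $G$ we construct a closed four-manifold whose fundamental group retracts onto $G$ and which carries a $C^2$-open set of Riemannian metrics with partially hyperbolic and transitive geodesic flow. In particular, robustly transitive geodesic flows exist on manifolds on which every Riemannian metric has conjugate points. The main step is a construction of partially hyperbolic metrics on all Stein domains of real dimension four.

## 1. Introduction

### 1.1. Main results

Let $(M,g)$ be a closed Riemannian manifold, with geodesic flow $\varphi^t:T^1M\to T^1M$. The metric is *robustly transitive* if every metric in some $C^2$-neighbourhood of $g$ has a topologically transitive geodesic flow. The classical examples are the metrics with Anosov geodesic flow. They exist only on very special manifolds. By Klingenberg's theorem [Kl] they have no conjugate points, so $M$ is aspherical, and $\pi_1(M)$ contains neither torsion nor a copy of $\mathbb Z^2$.

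Carneiro and Pujals [CP] found the first geodesic flows that are partially hyperbolic but not Anosov. De Jesus, Piñeyrúa and Romaña [dJPR1, dJPR2] gave further examples and proved that some of them are robustly transitive, even though they have conjugate points. All these metrics are deformations of a locally symmetric metric of negative curvature, and the transitivity criterion of [dJPR2] starts from a metric without conjugate points.

Transitive geodesic flows also exist on spheres and their products [Dn, BGR]. Those constructions use exact symmetries of the metric and give no robustness. This raises the following question.

**Question.** Does robust transitivity, or partial hyperbolicity, of a geodesic flow force the manifold to have the topology of an Anosov manifold?

The answer is negative in a strong sense: these properties place no restriction on the finitely presented subgroups of the fundamental group.

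**Theorem A.** *For every finitely presented group $G$ there is a closed connected four-manifold $M$ such that:*

1. *$G$ is a retract, and in particular a subgroup, of $\pi_1(M)$;*
2. *$M$ carries a nonempty $C^2$-open set of Riemannian metrics whose geodesic flows are partially hyperbolic and topologically transitive.*

An aspherical manifold has torsion-free fundamental group. Taking $G=\mathbb Z/2$ therefore gives:

**Corollary.** *There is a closed four-manifold that admits a robustly transitive, partially hyperbolic geodesic flow, and on which every Riemannian metric has conjugate points. It admits no metric with Anosov geodesic flow.*

One may also take $G=\mathbb Z^2$, or a group with unsolvable word problem. To our knowledge, these are the first partially hyperbolic geodesic flows, and the first robustly transitive ones, on manifolds that admit no Anosov metric.

The topology comes from Stein domains, through the following result. Its precise form is Theorem 3.3.

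**Theorem B.** *Let $W$ be a compact Stein domain of real dimension four, and let $\varepsilon>0$. The interior of $W$ carries a complete, asymptotically complex hyperbolic metric with sectional curvature in $[-7,\varepsilon]$ whose geodesic flow is uniformly partially hyperbolic.*

The other ingredient is a criterion for robust transitivity, Theorem 4.1. It assumes neither expansivity nor the absence of conjugate points.

### 1.2. Strategy of the proofs

**Step 1.** In the complex hyperbolic plane, the direction $Jv$ is expanded at rate $2$ along the geodesic of $v$, and the other unstable directions at rate $1$. As in [CP], we use a cone field around $Jv$. We show that it stays invariant on every complex hypersurface of $\mathbb{CH}^3$ whose second fundamental form has norm at most one.

**Step 2.** These hypersurfaces include a family that joins $\mathbb{CH}^2$ to a surface containing a *flat* totally geodesic Lagrangian plane. Moving slowly along the family, we bend a Lagrangian funnel into a cylinder and close it with an almost flat disc. This attaches a Stein $2$-handle and proves Theorem B.

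**Step 3.** We remove a wide tube around a totally geodesic curve in a closed complex hyperbolic surface. We replace it by a Stein domain with fundamental group $G$ and the same contact boundary.

**Step 4.** Every open set of geodesics contains one that eventually stays away from the new piece. The closed geodesics that stay far from it are homoclinically related. Both facts are robust, and together they give transitivity.

Several ideas are borrowed. The slow change of a metric far out in a complex hyperbolic tube is in the spirit of Farrell and Jones [FJ]. Mohsen [Mo] used the Gauss equation to obtain negative holomorphic curvature on topologically complicated manifolds. Stein fillings with prescribed fundamental group were obtained from Lefschetz fibrations in [AkO]. Finding orbits on unstable curves that avoid a bad region goes back to Mañé [Ma], and it underlies the SH property of [PS, dJPR2]. For geodesics avoiding convex sets see also [PP].

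### 1.3. Organization of the paper

Section 2 introduces the cone condition and recalls the facts we need about Stein domains. Section 3 proves Theorem B. Section 4 contains the transitivity criterion, and Section 5 proves Theorem A. Section 6 lists what remains open.

## 2. Preliminaries

Metrics are smooth. Complex hyperbolic space has sectional curvatures in $[-4,-1]$.

### 2.1. Partial hyperbolicity and the cone condition

A geodesic flow is *partially hyperbolic* if its contact distribution has a continuous invariant splitting $E^{ss}\oplus E^c\oplus E^{uu}$, where $E^{uu}\neq0$ is uniformly expanded, $E^{ss}\neq 0$ is uniformly contracted, and the rates in $E^c$ lie strictly between theirs.

Let $(M,g,J)$ be an almost Hermitian four-manifold. A vector $\xi$ in the contact distribution at $v\in T^1M$ is the initial condition $(Y,Y')$ of a Jacobi field orthogonal to $v$. Write
$$Y=p\,Jv+w,\qquad Y'=p'\,Jv+w',\qquad w,w'\perp v,Jv.$$
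Put $\lambda=\sqrt3$ and
$$\Theta(\xi)=\lambda pp'-\tfrac12\big(|w'|^2+\lambda^2|w|^2\big).$$
This quadratic form has signature $(1,5)$. Let $\dot\Theta$ be its derivative along the flow.

**Definition 2.1.** The pair $(g,J)$ satisfies the *cone condition* if $\dot\Theta-2\lambda\Theta$ is positive definite at every $v$.

The form $\dot\Theta$ depends continuously on $g$, $J$, $\nabla J$ and the curvature. On a closed manifold the condition is therefore $C^2$-open in $g$. When we perturb $g$, we replace $J$ by the nearby orthogonal almost complex structure given by polar decomposition.

**Lemma 2.2.** *If the cone condition holds with uniform bounds, the geodesic flow is partially hyperbolic, with $\dim E^{uu}=\dim E^{ss}=1$.*

*Proof.* The form $\Theta$ is uniformly strictly increasing along the linear flow $e^{-\lambda t}D\varphi^t$. By Lewowicz's criterion [Le], this linear flow is uniformly hyperbolic, with unstable dimension one. So the contact distribution splits as $E^{uu}\oplus F$, with growth rates above $\lambda$ on $E^{uu}$ and below $\lambda$ on $F$, uniformly. The map $v\mapsto-v$ gives a second splitting $E^{ss}\oplus F'$ for negative times. Comparing rates gives $E^{ss}\subset F$ and $E^{uu}\subset F'$. Take $E^c=F\cap F'$. ∎

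Let $\mathcal C=\{\Theta\ge0,\ p+p'\ge0\}$. It is a closed convex cone on which $|\xi|\le \mathrm{const}\cdot(p+p')$. A *cone arc* is a nonconstant Lipschitz arc in $T^1M$ whose tangent lies almost everywhere in $\mathcal C$. Under the cone condition we have two properties.

* **(C1)** For $t\ge0$, the map $\varphi^t$ takes cone arcs to cone arcs and multiplies their length by at least $\mathrm{const}\cdot e^{\lambda t}$.
* **(C2)** A cone arc contained in a ball of small radius $\epsilon$ has length at most $\mathrm{const}\cdot\epsilon$.

Property (C1) follows from the cone condition and compactness of the unit sphere. For (C2), choose a local coordinate whose differential at the centre of the ball is $p+p'$; it increases at a definite rate along the arc. By (C2) and the convexity of $\mathcal C$, a uniform limit of cone arcs of length one is a cone arc, with length bounded below.

**Definition 2.3.** A *trap* is a nonempty compact invariant set $K\subset T^1M$ such that, for some $\epsilon>0$, every point of $K$ lies on a cone arc of length at least $\epsilon$ contained in $K$.

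By (C1) and invariance, one can always take $\epsilon=1$. If the forward orbit of a cone arc stays in a compact set, its $\omega$-limit set is a trap. A Hausdorff limit of traps, for metrics converging in $C^2$, is a trap.

### 2.2. Complex hypersurfaces of $\mathbb{CH}^3$

**Lemma 2.4.** *Let $T\subset\mathbb{CH}^3$ be a complex hypersurface whose second fundamental form $B$ has operator norm at most $1$. Then $T$ satisfies the cone condition, with universal bounds. Its sectional curvatures lie in $[-6,0]$, and they are negative wherever $\|B\|<1$.*

*Proof.* Write the Jacobi equation as $Y''=\mathcal KY$. The Gauss equation gives
$$\langle\mathcal KY,Y\rangle=\langle\mathcal K_0Y,Y\rangle+|B(v,Y)|^2-\langle B(v,v),B(Y,Y)\rangle ,$$
where $\mathcal K_0$ equals $4$ on $Jv$ and $1$ on $\{v,Jv\}^\perp$. This gives the curvature bounds.

Relative to $\mathbb RJv\oplus\{v,Jv\}^\perp$, write
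$$\mathcal K=\begin{pmatrix}H&b^T\\ b&C\end{pmatrix}.$$
The form $B$ is complex bilinear. For a unit vector $w\perp v,Jv$, let $B_{ij}$ be its matrix in the unitary basis $(v,w)$. Then $|B_{11}|^2+|B_{12}|^2\le1$ and $|B_{12}|^2+|B_{22}|^2\le1$. Hence
$$H=4+2|B_{11}|^2\ge4,\qquad|\langle b,w\rangle|\le2|B_{11}||B_{12}|\le1,$$
$$|\langle Cw,w\rangle-1|\le|B_{12}|^2+|B_{11}||B_{22}|\le1 .$$
Put $m_\pm=\lambda w\pm w'$. Since $J$ is parallel, differentiation gives
$$\dot\Theta-2\lambda\Theta=\lambda(p'-\lambda p)^2+\lambda(H-3)p^2+p\langle b,m_-\rangle+\frac{\langle(3-C)m_+,m_+\rangle+\langle(9+C)m_-,m_-\rangle}{4\lambda}.$$
The right side is at least
$$\lambda(p'-\lambda p)^2+\frac{|m_+|^2}{4\lambda}+\Big(\lambda p^2-|p||m_-|+\frac{9}{4\lambda}|m_-|^2\Big),$$
which is positive definite. ∎

### 2.3. Stein domains

We use two standard facts; see [Go2, Ge].

* The manifold $\#^m(S^1\times S^2)$ has a unique positive tight contact structure up to isotopy.
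* Every compact connected Stein domain $W$ of real dimension four is obtained from $\natural^m(S^1\times D^3)$ by attaching $2$-handles along a Legendrian link for this structure. The framings are one less than the contact framings. The contact boundary of $W$ is the result of Legendrian surgery, that is, contact $(-1)$-surgery, on the link.

## 3. Partially hyperbolic metrics on Stein domains

We say that $(g,J)$ is *$\delta$-close* to a model at $x$ if some immersion of a ball of radius $2$ in the model, taking the centre to $x$, pulls $(g,J)$ back to within $\delta$ of the model structure in $C^{\lceil1/\delta\rceil}$.

The boundary of a domain is *$\delta$-horospherical* if, near each of its points, the manifold together with the domain is $\delta$-close to $\mathbb{CH}^2$ together with a horoball.

Two close structures can be interpolated across a collar of width one with a cutoff function, and the result is close to both. We do this without further comment.

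### 3.1. The models

Let $(\cdot,\cdot)$ be the Lorentz form on $\mathbb R^{1,3}$, extended complex bilinearly to $\mathbb C^4$. Then $\mathbb{CH}^3$ is the space of negative lines for the Hermitian form $(z,\bar z)$. Each of its points has a representative
$$z=\cos\tau\;e+i\sin\tau\;f,\qquad0\le\tau<\pi/4,$$
where $e\in\mathbb{RH}^3$ and $f$ is a unit tangent vector at $e$. For this representative, $(z,z)=-1$ and $(z,\bar z)=-\cos2\tau$. Declaring $\sqrt{-(z,z)}=1$ on these representatives fixes a holomorphic branch that is homogeneous of degree one. The level sets of $\tau$ are the equidistant hypersurfaces of $\mathbb{RH}^3$.

Fix $o\in\mathbb{RH}^3$ and a unit tangent vector $\nu$ at $o$. For $0\le\beta\le1$ put $n=\nu+\beta o$, so that $(n,n)=1-\beta^2$. Define
$$T_\beta=\{\Phi=0\}\subset\mathbb{CH}^3,\qquad\Phi(z)=(z,n)+\beta\sqrt{-(z,z)} .$$
Its real locus $N_\beta=T_\beta\cap\mathbb{RH}^3$ is the umbilic surface $(e,n)=-\beta$, which has curvature $\beta^2-1$. Thus $T_0=\mathbb{CH}^2$, and $N_1$ is a flat horosphere of $\mathbb{RH}^3$.

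**Lemma 3.1.**

1. *$T_\beta$ is a smooth complex hypersurface, and $\|B\|\le\beta\sqrt{\cos2\tau}$.*
2. *$T_\beta$ is a Hadamard manifold, negatively curved outside $N_\beta$. The surface $N_\beta$ is Lagrangian and totally geodesic, and its isometries extend to $T_\beta$.*
3. *Let $d$ be the distance to $N_\beta$ in $T_\beta$. For every $\delta$, the boundary of $\{d\le R\}$ is $\delta$-horospherical when $R$ is large, uniformly in $\beta$.*

*Proof.* At a point of $T_\beta$ with representative $z$ as above, $d\Phi(\zeta)=(\zeta,n-\beta z)$. This covector vanishes on $z$, and its squared Hermitian norm is $1+\beta^2(1-\cos2\tau)\ge1$. So $T_\beta$ is smooth.

At the unit representative $z/\sqrt{\cos2\tau}$, the Hessian of $\Phi$ is $-\beta\sqrt{\cos2\tau}\;Q$, where $Q(\zeta)=(\zeta,\zeta)+(z,\zeta)^2$. The Hermitian orthogonal complement of $z$ has a unitary basis consisting of two real vectors orthogonal to $e,f$, and
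$$\zeta_0=(\cos\tau\,f-i\sin\tau\,e)/\sqrt{\cos2\tau}.$$
In this basis $Q=\operatorname{diag}(1,1,\cos2\tau)$. The norm of $B$ is the norm of the Hessian restricted to the tangent space, divided by $|d\Phi|$. This proves (1).

For $\tau>0$, the equations of $T_\beta$ are $(f,n)=0$ and $\cos\tau\,(e,n)=-\beta$. So each level set of $\tau$ in $T_\beta$ is the unit tangent bundle of an umbilic surface parallel to $N_\beta$. It is a single orbit of the stabilizer of $n$, which is the isometry group of $N_\beta$. It follows that $T_\beta$ is diffeomorphic to $TN_\beta$. It is complete, because it is closed in $\mathbb{CH}^3$. Its real locus is the fixed set of complex conjugation. Now (2) follows from (1) and Lemma 2.4.

The level sets of $d$ are those of $\tau$, and $\tau\to\pi/4$ as $d\to\infty$. In this limit the complex hypersurface $T_\beta$ converges locally and smoothly to a totally geodesic $\mathbb{CH}^2$, by (1). The equidistant hypersurfaces of $\mathbb{RH}^3$ converge smoothly to horospheres of $\mathbb{CH}^3$. Their normal direction lies in $\mathbb C\zeta_0$, and
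$$|d\Phi(\zeta_0)|=\beta\tan\tau\sqrt{\cos2\tau}\longrightarrow0 .$$
So this normal direction becomes tangent to $T_\beta$. This proves (3). ∎

Identify $T_\beta$ with $TN_\beta$ by $u\mapsto\exp(Ju)$. Split the tangent space at $u\in T_xN_\beta$ into its horizontal and vertical copies of $T_xN_\beta$. By Lemma 3.1(2), the pair $(g,J)$ at $u$ is given by an $O(2)$-equivariant expression in $u$. This expression depends smoothly on $\beta$.

We can use the same expression on $TN$ for any Riemannian surface $N$ and any function $\beta:N\to[0,1]$. Call the result $TN(\beta)$. It has two properties.

* **(M1)** Fix $R$. If the derivatives of $\beta$, and the function $K_N-(\beta^2-1)$ with its derivatives, are small enough, then $TN(\beta)$ is as close as we wish to one of the $T_\beta$ at every point of $\{|u|\le R\}$.
* **(M2)** The complex tangencies of $\{|u|=R\}$ form the canonical contact structure of the unit tangent bundle.

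Property (M1) holds by continuity. For (M2), the reflection fixing $u$ preserves $J$. Its $(+1)$-eigenspace is therefore the complex line containing the normal vector, and its $(-1)$-eigenspace is the canonical contact plane.

### 3.2. Funnels

A *contact metric structure* on a three-manifold $Y$ is a contact form $\alpha$ together with a complex structure $I$ on $\ker\alpha$ for which $\gamma=\frac12d\alpha(\cdot,I\cdot)$ is positive. Extend $\gamma$ by zero on the Reeb field $Z$. The associated *funnel* is $Y\times\mathbb R$ with
$$g=dr^2+e^{2r}\gamma+e^{4r}\alpha^2,\qquad J\partial_r=e^{-2r}Z,\qquad J|_{\ker\alpha}=I.$$
For the Heisenberg structure
$$\alpha=dz-2y\,dx,\qquad\gamma=dx^2+dy^2,\tag{3.1}$$
the funnel is $\mathbb{CH}^2$ in horospherical coordinates.

**Lemma 3.2.** *For every small $\delta>0$ there is $\delta'>0$ with the following property. Let $P$ be a compact domain with $\delta'$-horospherical boundary. Then the complex tangencies of $\partial P$ form a contact structure.*

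*Let $(\alpha_1,I_1)$ be any contact metric structure for this cooriented contact structure. Then $(g,J)$ extends to $P\cup(\partial P\times[0,\infty))$ so that:*

* *it is $\delta$-close to $\mathbb{CH}^2$ at every added point;*
* *$e^r$ is strictly convex on the added part;*
* *it is the funnel of $(\alpha_1,I_1)$ for all large $r$.*

*Proof.* Let $\nu$ be the outward unit normal of $\partial P$. The form $\alpha=g(J\nu,\cdot)$ and the restriction $I$ of $J$ to $\ker\alpha$ are locally close to (3.1). So they form a contact metric structure. Its funnel is close to the given structure on an exterior collar of width one, and we interpolate there.

In Darboux coordinates, $\alpha$ is exactly the form in (3.1). A unit ball of the funnel at height $r$ is obtained from a small coordinate box by the dilation $(x,y,z)\mapsto(e^rx,e^ry,e^{2r}z)$. This dilation only brings the matrix of $I$ closer to a constant. So the funnel is close to $\mathbb{CH}^2$ for all $r\ge0$, and the error tends to zero as $r\to\infty$.

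Join $(\alpha,I)$ to $(\alpha_1,I_1)$ by a path $(\alpha_s,I_s)$ with the same kernel. Use the funnel formula with $s=s(r)$, where $s$ goes from $0$ to $1$ slowly and starts at a large height. After the dilation, the ratios $\alpha_s/\alpha_{s'}$ and the matrices of $I_s$ are nearly independent of $(x,y,z)$. The horizontal component of the normalized Reeb field is $O(e^{-r})$. Hence the structure remains close to $\mathbb{CH}^2$.

Finally, $r$ is everywhere close to a Busemann function. The exponential of a Busemann function is strictly convex, so $e^r$ is too. ∎

### 3.3. Attaching handles

By Lemmas 2.4 and 3.1, there is $\delta_*>0$ such that any structure that is everywhere $\delta_*$-close to one of the $T_\beta$ satisfies the cone condition with uniform bounds. So the next statement implies Theorem B.

**Theorem 3.3.** *Let $W$ be a compact connected Stein domain of real dimension four. Let $(\alpha_1,I_1)$ be a contact metric structure for its contact boundary, and let $0<\delta<\delta_*$. Then $W\cup(\partial W\times[0,\infty))$ carries a complete almost Hermitian structure such that:*

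1. *it is $\delta$-close at every point to one of the $T_\beta$;*
2. *it is the funnel of $(\alpha_1,I_1)$ for large $r$, and $e^r$ is strictly convex there;*
3. *its geodesic flow has no trap.*

*Proof.* Let $\delta'$ be given by Lemma 3.2.

**The $1$-handles.** Let $\Gamma_0\subset SO(2,1)$ be a Schottky group of rank $m$, and put $E_0=\mathbb{CH}^2/\Gamma_0$. This is the interior of a strictly pseudoconvex surface diffeomorphic to $\natural^m(S^1\times D^3)$. Its boundary $Y_0$ is fillable, hence tight. By §2.3, $W$ is obtained by attaching handles along a Legendrian link $L\subset Y_0$.

Choose a contact metric structure on $Y_0$ that equals (3.1) in a neighbourhood $V$ of $L$. There $x\in\mathbb R/\mathbb Z$, and each component of $L$ is given by $y=z=0$. This is possible by the Legendrian neighbourhood theorem.

Let $P_0\subset E_0$ be a large sublevel set of minus the logarithm of a boundary defining function. Its boundary is $\delta'$-horospherical and contactomorphic to $Y_0$. Lemma 3.2 extends $P_0$ to a complete manifold $E$ whose end is the funnel of the chosen structure.

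Over $V$, the end of $E$ is exactly an open subset of $\mathbb{CH}^2/\mathbb Z$. It contains the totally geodesic Lagrangian annuli
$$A=\{y=z=0\},\qquad\text{with metric }dt^2+e^{2t}dx^2,\quad t=r|_A .$$
Let $d$ be the distance to $A$. Far out in the funnel, a tube of any fixed radius around $A$ is the corresponding tube in $TA(0)$.

**A domain containing the annuli.** Choose a smooth function $\mu(a,b)$, nondecreasing in each variable, such that $\mu(a,b)=\min(a,b)$ for $|a-b|\ge1$ and $\mu(a+c,b+c)=\mu(a,b)+c$. Choose first $R$ large and then $r_1$ large. Let $P'\subset E$ be the domain which contains $P_0$ and is defined in the funnel by
$$\mu(r-r_1,d)\le R .$$
Away from $V$ this condition means $r\le r_1+R$. So $P'$ consists of a compact part and infinite tubes $\{d\le R\}$.

The boundary of $P'$ is as nearly horospherical as we wish. This is clear where $\mu$ equals one of its arguments. In the transition zone $d$ is large. The ideal centre of the horospheres $r=\mathrm{const}$ lies on the boundary of the real plane covering $A$, and a distant convex set subtends a small angle. So $d$ is smoothly close to $r+\mathrm{const}$ on unit balls, and the same holds for $\mu(r-r_1,d)$.

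**Closing the annuli.** Take $t_1\gg r_1+R$. Let $\vartheta(t)$ increase very slowly from $0$, for $t\le t_1$, to $\pi/2$. Replace each component of $A$ by the surface with metric
$$dt^2+h(t)^2dx^2,\qquad h'/h=\cos\vartheta,\qquad h=e^t\ \text{ for }t\le t_1 .$$
Put $\beta=\sin\vartheta$. The curvature of this surface is $\beta^2-1+\vartheta'\sin\vartheta$.

The surface ends in a flat cylinder of very large circumference. Close it with a fixed smooth disc that has a cylindrical collar, scaled to this circumference, and put $\beta=1$ on the disc. The curvature of the disc and its derivatives are very small. Call the resulting surface $N$.

Replace the tubes of $P'$ over $\{t\ge t_1\}$ by the tubes $\{|u|\le R\}$ in $TN(\beta)$. The structures agree exactly for $t\le t_1$. We obtain a compact domain $P$. By (M1) and Lemma 3.1(3), $P$ is everywhere $\delta$-close to one of the models and $\partial P$ is $\delta'$-horospherical, provided $t_1$ is large and $\vartheta$ is slow.

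**The contact boundary.** The domain $P$ is $P_0$ with $2$-handles attached along $L$. We check that its contact boundary is the Legendrian surgery.

The hypersurface $\partial P'$ is a graph over $Y_0\setminus L$. At unit scale, its complex tangencies are $C^1$-close to the pullback of the contact structure of $Y_0$. On the tubes, the map sending a normal geodesic to its endpoint is an exact contactomorphism onto a punctured neighbourhood of $L$, and it is close to the graph projection.

By Gray's theorem and (M2), $\partial P$ is therefore obtained from $Y_0$ as follows. One removes a standard neighbourhood of each component of $L$. One glues in the unit tangent bundle of the disc $\{t\ge t_1\}\subset N$, which is a standard neighbourhood of a Legendrian fibre.

Along the boundary of this disc, the radial vector field corresponds to the Reeb push-off of $L$. A vector field that extends over the disc without zeros turns once relative to the radial field. So the operation is contact surgery with coefficient $\pm1$, and the sign is independent of $L$. For the circle $\partial\mathbb{RH}^2\subset S^3$ the operation produces $T^1S^2=\mathbb{RP}^3$, whereas contact $(+1)$-surgery produces $S^1\times S^2$. The sign is thus $-1$.

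Hence $P$ is diffeomorphic to $W$, with the same contact boundary. Lemma 3.2 now supplies the funnel of $(\alpha_1,I_1)$, and (1) and (2) hold.

**There is no trap.** Let $K$ be a trap. A bounded complete geodesic cannot enter the last funnel, because $e^r$ is strictly convex there. So $K$ lies over $P$.

We claim that $K$ does not meet the tubes over $\{t\ge t_1-1\}$, if $t_1$ is large enough and $\vartheta$ is slow enough. Suppose this fails along a sequence of constructions in which $R$ and $r_1$ are fixed, $t_1\to\infty$, and the variation of $\vartheta$ becomes slower and slower. Base the domains at the offending points. A subsequence converges to $\{d\le R\}\subset T_\beta$ for some $\beta$. In the limit we obtain a cone arc all of whose complete geodesics stay in $\{d\le R\}$.

The convex function $d$ is constant on each of these geodesics. A positive value would give a flat strip outside $N_\beta$, contrary to Lemma 3.1(2). So the cone arc lies in $T^1N_\beta$. But $N_\beta$ is Lagrangian and totally geodesic, so a nonzero contact vector tangent to $T^1N_\beta$ has $p=p'=0$ and $\Theta<0$. This contradiction proves the claim.

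Thus $K$ consists of bounded geodesics of $E$. Convexity in the funnel of $E$ puts them in $P_0\subset E_0$. Both endpoints of any lift then belong to the limit set of $\Gamma_0$, which is totally disconnected. So every arc in $K$ lies in a single orbit. A cone arc is tangent to the contact distribution and cannot lie in an orbit. This proves (3). ∎

## 4. Robust transitivity criterion

Let $(X,g_X)$ be a closed complex hyperbolic surface, and let $S\subset X$ be a closed connected totally geodesic complex curve. Write $X_r$ for the set of points at distance at least $r$ from $S$.

**Theorem 4.1.** *For every $R_1>0$ there is $D>R_1$ with the following property. Suppose that $S$ has an embedded tube of radius $D$. Let $(M,g_0,J)$ be a closed connected almost Hermitian manifold obtained from $X_{R_1}$ by gluing in a compact piece, keeping the structure on $X_{R_1}$ unchanged. Assume that:*

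1. *$(g_0,J)$ satisfies the cone condition;*
2. *no trap lies over the closure of $M\setminus X_{D-1}$.*

*Then $g_0$ is robustly transitive.*

### 4.1. Avoiding convex sets

In a Hadamard manifold with curvature at most $-1/4$, we use the visual distance $e^{-(\zeta|\zeta')_x/2}$ on the sphere at infinity, seen from $x$. A geodesic segment, ray or line is *$a$-clear* of a family of sets if it stays at distance greater than $a$ from every member.

**Lemma 4.2.** *For $\theta,a>0$ there is $s=s(\theta,a)>a$ with the following property. Consider a family of closed convex sets that are pairwise at distance at least $s$, and a point $x$ at distance at least $s$ from each of them. Every path at infinity with visual diameter at least $\theta$ contains the endpoint of an $a$-clear ray from $x$.*

*Proof.* For a member $A$, let $x_A$ be the point of its closed $a$-neighbourhood nearest to $x$. Every ray from $x$ that meets this neighbourhood passes within a universal distance of $x_A$. So the endpoints of these rays, the *shadow* of $A$, form a set of diameter at most $\sigma_A=c\,e^{-d(x,x_A)/2}$, with $c$ universal.

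Say that $A$ has generation $k$ if
$$\theta10^{-k-2}<\sigma_A\le\theta10^{-k-1}.$$
For $s$ large, every generation is nonnegative.

We construct nested subpaths $Z_k$ of diameter $\theta10^{-k}$ such that $Z_{k+1}$ misses all shadows of generation $k$. Suppose the shadows of two members $A,A'$ of generation $k$ meet $Z_k$. The corresponding rays stay a bounded distance apart until they pass near $x_A$ and $x_{A'}$. So $d(x_A,x_{A'})$ is bounded in terms of $\theta$, and $A=A'$ if $s$ is large.

Thus at most one shadow of generation $k$ meets $Z_k$. Some point of $Z_k$ is at distance at least $0.45\,\theta10^{-k}$ from that shadow. Take for $Z_{k+1}$ a subpath of the required diameter through this point. The common point of the $Z_k$ lies in no shadow. ∎

**Lemma 4.3.** *There are universal constants $\ell_0,\theta>0$ such that the following holds for every metric sufficiently $C^2$-close to $g_X$. The forward endpoints of a cone arc of length $\ell_0$ in $T^1\widetilde X$ have visual diameter at least $\theta$, seen from the base point of any of its vectors.*

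*Proof.* Choose $\ell_0$ small and $T$ large. If the endpoints have small enough visual diameter, convexity of distance keeps all the geodesics within $2\ell_0$ of one of them up to time $T+1$. The image of the arc under $\varphi^T$ then lies in a ball of radius $\mathrm{const}\cdot\ell_0$. By (C2), its length is at most $\mathrm{const}\cdot\ell_0$, with a constant independent of $T$. This contradicts (C1) for large $T$. All constants depend only on the geometry of $\mathbb{CH}^2$. ∎

### 4.2. Proof of the criterion

Decrease $\theta$ so that the sphere at infinity contains three disjoint paths of visual diameter at least $\theta$. Let $c$ be a constant such that, in curvature at most $-1/4$, each side of a geodesic polygon with at most six sides lies within $c$ of the other sides. Ideal vertices are allowed. Put
$$a=R_1+3+c,\qquad s_1=s(\theta,a+2),\qquad s_2=s(\theta,s_1+3),\qquad D=s_2+4 .$$

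Let $g$ be $C^2$-close to $g_0$. It satisfies the cone condition. Since limits of traps are traps, it has no trap over the closure of $M\setminus X_{D-1}$.

Choose a metric $g'$ on $X$ that is close to $g_X$, equals $g$ on $X_{R_1+1}$, and equals $g_X$ outside $X_{R_1}$. It has curvature at most $-1/4$. The lifts of $S$ to $(\widetilde X,g')$ are convex and pairwise at distance greater than $s_2$. From now on, clearness refers to this family. An $(R_1+2)$-clear geodesic of $g'$ projects to a geodesic of $g$.

Let $\Omega\subset X$ be the set of points at $g'$-distance at least $s_1$ from $S$. It is the complement of a tube around a submanifold of codimension two, so it is connected.

**Step 1: every open set $U\subset T^1M$ has a forward image containing the initial vector of an $(s_1+2)$-clear ray.**

Choose a cone arc in $U$. By (C1), its images at all large times are longer than $\ell_0$. They cannot all stay over $M\setminus X_{D-1}$, since their $\omega$-limit set would be a trap. So some forward image of $U$ contains a cone arc of length $\ell_0$ whose base points are at distance greater than $s_2$ from $S$.

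Let $x$ be one of these base points. Lemmas 4.3 and 4.2 give a vector on the arc whose endpoint is that of an $(s_1+3)$-clear ray from $x$. The ray of this vector stays within $\ell_0<1$ of that ray, so it is $(s_1+2)$-clear.

**Step 2: a homoclinic class.**

Call the axis of a closed geodesic *visible* from $x\in\widetilde X$ if it is $(a+1)$-clear and is joined to $x$ by an $(a+1)$-clear segment.

An $(a+2)$-clear ray from $x$ returns arbitrarily close to itself in $T^1X$, at arbitrarily late times. By the Anosov closing lemma for $g'$, there is then a visible axis that follows the ray closely along a late segment. Its forward endpoint is as close as we wish to the endpoint of the ray.

If $x$ projects into $\Omega$, Lemma 4.2 gives three such rays with distinct endpoints. So at least two distinct axes are visible from $x$.

Let $\ell\ne\ell'$ be axes visible from points $x,x'$ over $\Omega$, with $d(x,x')\le1$. Distinct axes have no common endpoint. Consider the geodesic joining either end of $\ell$ to either end of $\ell'$. It lies within $c$ of the union of the two axes, the two connecting segments and $[x,x']$. So it is $(R_1+2)$-clear.

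Thus the closed geodesics of $\ell$ and $\ell'$, with any orientations, are joined in both directions by heteroclinic orbits of $g$. The curvature is negative along all these orbits. So the periodic orbits are hyperbolic and the heteroclinic intersections are transverse.

Since $\Omega$ is connected, all closed geodesics visible from points over $\Omega$, with both orientations, are homoclinically related for the flow of $g$.

**Step 3: transitivity.**

Let $U,V\subset T^1M$ be nonempty open sets. By Step 1, some $\varphi^t(U)$ contains a vector $v$ with an $(s_1+2)$-clear ray. Choose a visible axis that follows a very late segment of this ray. The vector at the base point of $v$ that points to the forward end of the axis is close to $v$, and its ray is $(R_1+2)$-clear. So $U$ meets the stable manifold of a periodic orbit $\gamma_1$ in the class of Step 2.

Apply the same argument to $-V$. It shows that $V$ meets the unstable manifold of a periodic orbit $\gamma_2$ in the same class.

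By the inclination lemma, the forward orbit of $U$ accumulates on $W^u(\gamma_1)$, and hence on $W^u(\gamma_2)$. So it meets $V$. This proves Theorem 4.1. ∎

## 5. Proof of Theorem A

### 5.1. Complex hyperbolic surfaces

**Lemma 5.1.** *For every odd $g\ge3$ there is a Riemann surface $S$ of genus $g$ with the following property. For every $D$, it embeds as a totally geodesic curve in a closed complex hyperbolic surface $X$ so that:*

* *$S\cdot S=1-g$;*
* *$S$ has an embedded tube of radius $D$;*
* *$\pi_1(X)$ retracts onto $\pi_1(S)$.*

*Proof.* We use a surface of Livné [Li, BHH]. The elliptic modular surface of level $7$ fibres over a curve $S_0$ of genus $3$. It has $49$ disjoint sections, each of self-intersection $-14$. Livné showed that it has a cyclic cover $X_0$ of degree $7$, branched along these sections, which is a compact quotient of the ball. Its Chern numbers are $c_1^2=7056=3c_2$.

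A branch curve in $X_0$ is a section of $X_0\to S_0$ and has self-intersection $-2$. It is fixed pointwise by the deck group, which acts by isometries, so it is totally geodesic.

Pull $X_0$ back by an unramified cover $S\to S_0$ of degree $(g-1)/2$. We obtain a ball quotient $X_1$ with a totally geodesic section $S$ of self-intersection $1-g$. The fibration gives a retraction $\pi_1(X_1)\to H=\pi_1(S)$.

A retract of a residually finite group is an intersect of subgroups of finite index. Only finitely many double cosets $H\gamma H\ne H$ move the lift $\widetilde S$ to within distance $2D$ of itself. Choose a subgroup of finite index that contains $H$ and misses representatives of these double cosets. The corresponding cover is $X$, and the retraction restricts to its fundamental group. ∎

The metric on the tube around $S$ is
$$dr^2+\cosh^2r\;g_S+\sinh^2r\cosh^2r\;\alpha^2,\tag{5.1}$$
where $g_S$ has curvature $-4$ and $\alpha$ is the connection form of the unit normal bundle. As $r\to\infty$, this structure becomes arbitrarily close to the funnel of $\alpha/4$. Its contact manifold $Y_g$ is the circle bundle of Euler number $1-g$ over $S$, with its invariant transverse contact structure. The metric (5.1) depends on $S$ and its normal bundle, and not on $D$.

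### 5.2. Stein fillings

**Lemma 5.2.** *For every finitely presented group $G$ there are an odd $g\ge3$ and a Stein filling $W$ of $Y_g$ with $\pi_1(W)\cong G$, such that the circle fibre of $Y_g$ is null-homotopic in $W$.*

*Proof.* By Gompf [Go1], there is a closed symplectic four-manifold $(Z,\omega)$ with fundamental group $G$. We may take $[\omega]$ integral. By Donaldson [Do] and Smith [Sm], it has Lefschetz pencils with irreducible fibres dual to $k[\omega]$, for arbitrarily large $k$ divisible by $4$. The number $b$ of base points and the genus $g$ of the fibre satisfy
$$b=k^2\omega^2,\qquad g-1=\tfrac12\big(k^2\omega^2+k\,K_Z\cdot\omega\big).$$
So $g$ is odd, and $b>g-1\geq 2$ for large $k$.

Blow up all but $g-1$ of the base points. Let $W$ be the complement of a tubular neighbourhood of a smooth fibre. An exceptional sphere meets this fibre once, so the meridian of the fibre is null-homotopic in $W$. Consequently $\pi_1(W)=\pi_1(Z)=G$.

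The manifold $W$ is a Lefschetz fibration over the disc. Its fibre has genus $g$ and $g-1$ boundary components. Its vanishing cycles are nonseparating, and its total monodromy is the product of the boundary twists.

Such a fibration is a Stein domain [LP, AO], and its contact boundary is supported by the boundary open book [Pl]. This open book supports the invariant transverse contact structure on the circle bundle of Euler number $1-g$ [EO]. ∎

### 5.3. Conclusion of the proof

Given $G$, take $g$ and $W$ from Lemma 5.2, and take $S$ from Lemma 5.1. Apply Theorem 3.3 to $W$, with a small $\delta$ and with the contact metric structure whose funnel is asymptotic to (5.1).

Choose $R_1$ so large that, for $r\ge R_1-1$, the structure on the completion of $W$ is this funnel and is very close to (5.1). Let $D$ be given by Theorem 4.1, and let $X$ be given by Lemma 5.1. Define
$$M=\big(W\cup(\partial W\times[0,R_1])\big)\cup X_{R_1},$$
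interpolating between the two structures on $R_1-1\le r\le R_1$. Call the resulting metric $g_0$.

The structure on $M$ is everywhere close to one of the models. So it satisfies the cone condition, and by Lemma 2.2 its geodesic flow is partially hyperbolic. The same holds for all $C^2$-nearby metrics.

The function $e^r$ is strictly convex on $R_1-1\le r<D$. So a trap over the closure of $M\setminus X_{D-1}$ would lie in $\{r<R_1-1\}$, and it would be a trap of the completion of $W$. Theorem 3.3(3) excludes this. By Theorem 4.1, $g_0$ is robustly transitive. This proves (2).

For (1), recall that the homomorphism $\pi_1(Y_g)\to\pi_1(W)=G$ kills the fibre class. This class generates the centre of $\pi_1(Y_g)$, so the statement does not depend on how $\partial W$ is identified with $Y_g$. The homomorphism therefore factors through some $\psi:\pi_1(S)\to G$. Let $\varrho$ be the retraction of Lemma 5.1. The composition
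$$\pi_1(X_{R_1})\longrightarrow\pi_1(X)\xrightarrow{\ \varrho\ }\pi_1(S)\xrightarrow{\ \psi\ }G$$
and the identity map of $\pi_1(W)=G$ agree on $\pi_1(Y_g)$. By van Kampen's theorem they define a homomorphism $\pi_1(M)\to G$ that is a left inverse of $\pi_1(W)\to\pi_1(M)$. ∎

## 6. Further comments

It is conjectured in [dJPR2] that every robustly transitive geodesic flow has a dominated splitting. Our examples are consistent with that conjecture, and we do not settle it. They do show that it cannot be approached by proving that the manifold carries an Anosov metric, or even a metric without conjugate points.

Three questions remain open here.

1. Is there a partially hyperbolic or robustly transitive geodesic flow on a simply connected closed manifold? Our construction always retains a large complex hyperbolic piece.
2. Does Theorem A hold in higher dimensions? Lemma 5.2 is specific to dimension four.
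3. Are the metrics of Theorem A stably ergodic? The argument of Section 4 gives only topological transitivity.
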